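# Gaussian Spin Glasses on Trees: Uniqueness of the Replica-Symmetric Cavity Solution

Claude

*Autonomous unpublished manuscript*

**Abstract.** The replica-symmetric cavity method describes an Ising spin glass on a tree or a sparse random graph by a fixed point of a distributional recursion. Uniqueness of this fixed point was known at high temperature or low connectivity. Inside the spin glass phase, rigorous work going back to Chayes, Chayes, Sethna and Thouless (1986) constructs solutions by local methods. We settle the global question for Gaussian couplings and their scale mixtures: there is at most one non-trivial fixed point, and the recursion converges from every initial law. This holds at every temperature, including zero, for every external field and every degree distribution of finite mean. The main tool is a positivity property of the Gaussian cavity map, which makes the spin glass dual to a branching process of Fourier frequencies.

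We also show that, in a non-zero field and on an arbitrary tree, the law of the root field forgets the boundary condition exponentially fast. Further consequences are a unique minimizer for the replica-symmetric bound of the Viana–Bray model and a uniqueness theorem for the Lévy spin glass.

## I. Main result and motivation

Fix an inverse temperature $\beta\in(0,\infty]$. For $j\in\mathbb R$ and $h\in[-\infty,\infty]$, let

$$
f(j,h)=\begin{cases}\beta^{-1}\tanh^{-1}(\tanh\beta j\,\tanh\beta h),&\beta<\infty,\\ \operatorname{sgn}(j)\operatorname{sgn}(h)\min(|j|,|h|),&\beta=\infty.\end{cases}
$$

The *cavity operator* $\mathcal Q$ sends a probability law $\mu$ on $[-\infty,\infty]$ to the law of

$$
H+\sum_{i=1}^{d}f(J_i,h_i).\tag{1}
$$

Here $h_i\sim\mu$, the $J_i$ are copies of a real *coupling* $J$, the *degree* $d$ takes values in $\{0,1,2,\dots\}$, and the *external field* $H$ is real. All these variables are independent. We call $\mu$ a *fixed point* if $\mathcal Q\mu=\mu$, and we call $\delta_0$ the *trivial* law. It is a fixed point exactly in *zero field*, meaning $H=0$ almost surely. In that case we write $\mathcal Q_0$ for $\mathcal Q$.

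We say that $J$ is a *Gaussian mixture* if $J=\sigma G$, where $G$ is standard normal and $\sigma\ge0$ is independent of $G$ and not almost surely zero. The main example is the Gaussian itself. Laplace, Student, symmetric stable and diluted Gaussian couplings are also of this form. Put $\theta(j)=\tanh\beta j$, with $\theta(j)=\operatorname{sgn}(j)$ when $\beta=\infty$, and let

$$
\lambda=\mathbb E d\cdot\mathbb E\,\theta(J)^2 .
$$

**Theorem 1.** *Let $J$ be a Gaussian mixture, and suppose that $\mathbb Ed<\infty$ or $\mathbb EJ^2<\infty$. For every $\beta\in(0,\infty]$ and every law of $H$, there is a fixed point $\mu_*$ such that $\mathcal Q^n\mu\to\mu_*$ weakly for all $\mu\ne\delta_0$. In a non-zero field this also holds for $\mu=\delta_0$. In particular, there is at most one non-trivial fixed point. One exists if and only if the field is non-zero or $\lambda>1$.*

No symmetry, regularity or moment condition is placed on $\mu$ or $H$. A constant field is allowed.

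Some hypothesis on $J$ is necessary, since the statement fails for $\pm1$ couplings at zero temperature (Section V-B). We do not decide the case of $\pm1$ couplings at positive temperature.

### A. Derivation of the recursion

Let $T$ be a locally finite tree with root $o$. Write $|v|$ for the depth of $v$, $v^-$ for its parent, and $L_n$ for the set of vertices of depth $n$. Attach independent copies $J_v$ of $J$ to the edges $(v^-,v)$, and independent copies $H_v$ of $H$ to the vertices. For $\beta<\infty$, a boundary condition $b\in[-\infty,\infty]^{L_n}$ defines a Gibbs measure on spins $x_v=\pm1$ with weights

$$
\exp\beta\Big(\sum_{0<|v|\le n}J_vx_{v^-}x_v+\sum_{|v|<n}H_vx_v+\sum_{|v|=n}b_vx_v\Big).\tag{2}
$$

An infinite $b_v$ freezes the spin $x_v$.

The sum $\sum_{y=\pm1}e^{\beta(jxy+hy)}$ is proportional, as a function of $x=\pm1$, to $e^{\beta f(j,h)x}$. Summing out the spins one level at a time therefore shows that the root magnetization is $\tanh\beta h_o$, where

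$$
h_v=b_v\quad(|v|=n),\qquad h_v=H_v+\sum_{w:\,w^-=v}f(J_w,h_w)\quad(|v|<n).\tag{3}
$$

We use (3) for $\beta=\infty$ as well, and write $h_o^{n,b}$ to show the dependence on the boundary. If $T$ is a Galton–Watson tree with offspring $d$ and the $b_v$ are independent samples from $\mu$, then $h_o$ has law $\mathcal Q^n\mu$. Theorem 1 thus identifies the infinite-volume limit for all such boundary conditions.

### B. The cavity equation and previous work

The equation $\mathcal Q\mu=\mu$ is the replica-symmetric equation of the Viana–Bray model [1] when $d$ is Poisson, and of the Bethe lattice spin glass [2], [3, Eq. (6)] when $d$ is constant. It is exact on trees with independent boundary fields. On random graphs, replica symmetry is expected to break at low temperature [3], and the free energy is given by the Mézard–Parisi formula [4], [5]. The equation then describes the first level of that hierarchy.

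Chayes, Chayes, Sethna and Thouless [6] located the transition for $\pm J$ couplings and used bifurcation theory to construct a non-trivial solution just below it. Carlson et al. [7] extended the bifurcation analysis to biased couplings and external fields. Bleher [8] constructed a stable solution at zero temperature. Pemantle and Peres [9] determined, on general trees, when the root magnetization tends to zero.

On the uniqueness side, Guerra and Toninelli [10] showed that the zero-field Viana–Bray equation with bounded couplings has only the trivial solution when $\lambda<1$. For general diluted models, uniqueness is known at sufficiently high temperature or on subcritical graphs; see Talagrand [11] and Biswas, Chen and Sen [12]. To our knowledge, global uniqueness and convergence throughout the spin glass phase were not known for any coupling distribution.

Three related equations have been understood at all temperatures. In the Sherrington–Kirkpatrick model the unknown is a single number, and uniqueness is the Latała–Guerra lemma [11]. Theorem 1 is its counterpart at finite connectivity. Dembo and Montanari [13] treated the ferromagnet. Yu and Polyanskiy [14] treated broadcasting on trees, where the boundary spins are sampled from the Gibbs measure. That sampling leads to a different recursion from ours; see [15].

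### C. Extension to arbitrary trees

In a non-zero field, neither the tree nor the boundary condition needs to be homogeneous, and the convergence has a uniform rate. We write $\hat\mu$ for the characteristic function of $\mu$.

**Theorem 2.** *Let $J$ be a Gaussian mixture with $\mathbb EJ^2<\infty$, let the field be non-zero, and let $\beta\in(0,\infty]$. There is $\rho<1$, depending only on $\beta$ and the laws of $J$ and $H$, with the following property. For every locally finite rooted tree $T$ there is a law $\mu_T$ on $\mathbb R$ such that*

$$
\sup_{b}\ \sup_{t\in\mathbb R}\Big|\mathbb E\exp(it\,h_o^{n,b})-\hat\mu_T(t)\Big|\le 2\rho^{\,n-1}\qquad(n\ge1).
$$

The supremum is over deterministic $b$, so random boundary conditions independent of the disorder are also covered. The theorem concerns the law of $h_o$. For a fixed sample of the disorder, $h_o$ is expected to keep depending on the boundary below the de Almeida–Thouless line [2], [7].

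### D. Organization of the paper

Section II introduces the dual branching process and deduces Theorem 1 from three intermediate statements. Section III proves the two main ones, together with Theorem 2. The third is proved in the Appendix. Section IV gives consequences for infinite-volume states, the order parameter and the variational bound. Section V treats Lévy couplings and discusses the hypothesis on $J$.

## II. Proof ideas and outline

We use the following elementary properties of $f$. It is continuous and odd in each variable. It satisfies $|f(j,h)|\le\min(|j|,|h|)$ and $f(j,\pm\infty)=\pm j$. For non-negative arguments it is non-decreasing, concave and $1$-Lipschitz in each variable, with slope $\theta(j)$ at $h=0$. The function for $\beta=\infty$ is the pointwise limit of those for finite $\beta$.

The variable (1) is bounded in absolute value by $|H|+\sum_{i\le d}|J_i|$, so the range of $\mathcal Q$ is tight. Also, $\mathcal Q$ is weakly continuous. Hence, if the characteristic functions of $\mathcal Q^n\mu$ converge pointwise, then $\mathcal Q^n\mu$ converges weakly to a fixed point.

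The Fourier transform turns the sum in (1) into a product. The difficulty is the nonlinear map $f$. Our key result is that, after averaging over a Gaussian coupling, this map acts on frequencies as a Markov kernel. We adopt the convention

$$
\cos(\xi h)=\mathbf 1\{\xi=0\}\qquad\text{for }h=\pm\infty .
$$

**Theorem 3 (Positivity).** *Let $J$ be a Gaussian mixture and $\beta\in(0,\infty]$. For each $t\ge0$ there is a unique probability measure $\nu_t$ on $[0,\infty)$ such that*

$$
\mathbb E\,e^{itf(J,h)}=\int\cos(\xi h)\,\nu_t(d\xi)\qquad\text{for all }h\in[-\infty,\infty].\tag{4}
$$

In particular, $\nu_t(\{0\})=\mathbb E\cos tJ$ and $\nu_0=\delta_0$. By Lévy's continuity theorem, $t\mapsto\nu_t$ is weakly continuous, so it is a Markov kernel.

**Definition 4 (Frequency process).** Set $\xi_o=t$. Given the frequencies up to depth $n$, draw $\xi_v\sim\nu_{\xi_{v^-}}$ independently for $v\in L_{n+1}$. A vertex is *active* if $\xi_v>0$. Let $Z_n$ be the number of active vertices in $L_n$, and let $\mathcal E$ be the event that $Z_n=0$ for some $n$.

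We write $\mathbf P_t$ and $\mathbf E_t$ for the law and expectation of this process, including the randomness of $T$ when it is a Galton–Watson tree. All descendants of an inactive vertex are inactive.

**Proposition 5 (Duality).** *Fix $T$, the fields $(H_v)$ and a boundary condition $b$ at depth $n\ge1$. For $t\ge0$, the average over the couplings satisfies*

$$
\mathbb E_J\,e^{it(h_o-H_o)}=\mathbf E_t\Big[\prod_{0<|v|<n}\cos(\xi_vH_v)\prod_{|v|=n}\cos(\xi_vb_v)\Big].\tag{5}
$$

*Proof.* For $|v|<n$, let $\Phi_v(t)=\mathbb E_J e^{it(h_v-H_v)}$. Independence of the subtrees and (4) give

$$
\Phi_v(t)=\prod_{w:\,w^-=v}\int\mathbb E_J\cos(\xi h_w)\,\nu_t(d\xi).
$$

In particular, $\Phi_v$ is real. Thus $\mathbb E_J\cos(\xi h_w)$ equals $\cos(\xi H_w)\Phi_w(\xi)$ if $|w|<n$, and $\cos(\xi b_w)$ if $|w|=n$. Induction from the boundary proves (5). ∎

Let $\varphi_H(t)=\mathbb Ee^{itH}$, $a_H(\xi)=\mathbb E\cos\xi H$ and $a_\mu(\xi)=\int\cos(\xi h)\,\mu(dh)$. On the Galton–Watson tree, averaging (5) gives

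$$
\widehat{\mathcal Q^n\mu}(t)=\varphi_H(t)\,\mathbf E_t\Big[\prod_{0<|v|<n}a_H(\xi_v)\prod_{|v|=n}a_\mu(\xi_v)\Big].\tag{6}
$$

The initial law enters only when the frequency process reaches depth $n$. The next theorem shows that this event contributes nothing in the limit, even if its probability stays positive.

**Theorem 6.** *Under the hypotheses of Theorem 1, for every $\mu\ne\delta_0$ and $t>0$,*

$$
\mathbf E_t\Big[\prod_{|v|=n}|a_\mu(\xi_v)|\,;\ Z_n>0\Big]\longrightarrow0 .
$$

For $\mu=\delta_\infty$ in zero field, (6) equals $\mathbf P_t(Z_n=0)$. Hence $\mathcal Q_0^n\delta_\infty$ converges to a fixed point $\mu_\infty$ of $\mathcal Q_0$, and

$$
\hat\mu_\infty(t)=\mathbf P_t(\mathcal E),\qquad t\ge0.\tag{7}
$$

**Proposition 7.** *The law $\mu_\infty$ is non-trivial if and only if $\lambda>1$. If $\mathbb Ed<\infty$, it has finite variance.*

This threshold is the classical one [2], [6], [10]. The Appendix proves it in the generality needed here.

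*Proof of Theorem 1.* For $t>0$, define

$$
\varphi_*(t)=\varphi_H(t)\,\mathbf E_t\Big[\mathbf 1_{\mathcal E}\prod_{v\ne o}a_H(\xi_v)\Big].\tag{8}
$$

On $\mathcal E$, only finitely many factors differ from $1$. The integrands in (6) and (8) coincide on $\{Z_n=0\}$, so

$$
\big|\widehat{\mathcal Q^n\mu}(t)-\varphi_*(t)\big|\le\mathbf E_t\Big[\prod_{0<|v|<n}|a_H(\xi_v)|\prod_{|v|=n}|a_\mu(\xi_v)|\,;\,Z_n>0\Big]+\mathbf P_t(\mathcal E,\,Z_n>0).
$$

The last term tends to zero. If $\mu\ne\delta_0$, so does the first, by Theorem 6. If the field is non-zero, then for any $\mu$ and $n\ge2$ the first term is at most

$$
\mathbf E_t\Big[\prod_{|v|=n-1}|a_H(\xi_v)|\,;\,Z_{n-1}>0\Big].
$$

This tends to zero by Theorem 6 applied to the law of $H$.

In both cases, $\mathcal Q^n\mu$ converges to a fixed point $\mu_*$ determined by (8). In a non-zero field, $\mu_*\ne\delta_0$ because $\delta_0$ is not a fixed point. In zero field, $\mu_*=\mu_\infty$ and Proposition 7 applies. ∎

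### A. Comparison to earlier methods

A contraction argument that runs two copies of (3) with the same disorder shows that the root forgets the boundary sample by sample. In zero field with $\lambda>1$ this is false, because reversing all boundary spins reverses $h_o$. The monotonicity used in [13] requires positive couplings. The channel comparison in [14] concerns laws of log-likelihood ratios, a class that $\mathcal Q$ does not preserve. Theorem 3 supplies the order that replaces these: pointwise comparison of characteristic functions.

Two devices in the proof are borrowed. Writing the solution of a nonlinear equation as an expected product over a branching process goes back to McKean [16] and, in Fourier variables, to Le Jan and Sznitman [17]. To prove Theorem 6, we track the best constant in a one-parameter comparison with the fixed point and show that the recursion improves it. This is the role of the degradation index in [14], and the argument is classical for concave operators [18].

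## III. Technical details

### A. Proof of Theorem 3

The main case is $\beta=1$ with $J\sim N(0,\tau)$. Let $p_\tau$ be the density of this law. We show that the Fourier transform of $e^{itf(j,h)}$ in $h$ is governed by a differential equation in $j$. Its solution oscillates, but every term of its perturbation series has non-negative Gaussian averages.

For $\beta=1$,

$$
f(j,h)=\tfrac12\log\frac{\cosh(j+h)}{\cosh(j-h)},\qquad f_h(j,h)=\frac{\sinh2j}{\cosh2j+\cosh2h},
$$

where subscripts denote partial derivatives. Fix $t>0$. For real $\xi\ne0$ and $j\ge0$, define

$$
M_\xi(j)=\int_{\mathbb R}e^{i(tf(j,h)-\xi h)}f_h(j,h)\,dh=2\int_0^\infty\cos\big(tf(j,h)-\xi h\big)f_h(j,h)\,dh.\tag{9}
$$

**Proposition 8.** *Put $\omega=(t^2+\xi^2)^{1/2}$ and $m=\pi\xi/\sinh(\pi\xi/2)>0$. Then $|M_\xi(j)|\le2j$, and*

$$
M_\xi''+\omega^2M_\xi=2t\xi\coth(2j)\,M_\xi\quad(j>0),\qquad M_\xi(0)=0,\quad M_\xi'(0)=m.\tag{10}
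$$

*Proof.* The bound follows from $\int_{\mathbb R}f_h\,dh=2j$.

Let $A_\pm=\tanh(j\pm h)$. Then $f_j=(A_+-A_-)/2$, $f_h=(A_++A_-)/2$ and $f_{jj}=f_{hh}$. The addition formula for $\tanh$ gives

$$
1+f_h^2-f_j^2=1+A_+A_-=2\coth(2j)\,f_h .
$$

Consequently $\Psi=e^{itf}$ satisfies

$$
\Psi_{jj}-\Psi_{hh}+t^2\Psi=t^2(1+f_h^2-f_j^2)\Psi=-2it\coth(2j)\,\Psi_h .
$$

The coefficients of this equation do not depend on $h$, so $\Psi_h=itf_h\Psi$ satisfies it too. The function $\Psi_h$ and all its derivatives are $O(e^{-2|h|})$, locally uniformly in $j\in\mathbb R$. Multiplying by $e^{-i\xi h}$ and integrating by parts gives the equation in (10).

Finally, at $j=0$ we have $f=f_h=0$ and $f_{jh}=\operatorname{sech}^2h$. Thus $M_\xi(0)=0$ and $M_\xi'(0)=\int e^{-i\xi h}\operatorname{sech}^2h\,dh=m$. ∎

Call a real function $F$ on $(0,\infty)$ *Gauss-positive* if $\int_0^\infty Fp_\tau\,dj\ge0$ for every $\tau>0$.

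**Proposition 9.**

1. *If $F$ is Gauss-positive and $|F(j)|\le Cje^{Cj}$, then $\coth(2j)F(j)$ is Gauss-positive.*
2. *Let $Y\in C^1[0,\infty)\cap C^2(0,\infty)$, with $|Y|,|Y'|,|Y''|\le Ce^{Cj}$, $Y(0)=0$ and $Y'(0)\ge0$. If $Y''+\omega^2Y$ is Gauss-positive, then so is $Y$.*

*Proof.* For $j>0$ and $a>0$,

$$
\coth2j=1+2\sum_{k\ge1}e^{-4kj},\qquad e^{-aj}=\int_0^\infty e^{-rj^2}\,\frac{a\,e^{-a^2/(4r)}}{2\sqrt\pi\,r^{3/2}}\,dr .
$$

Thus $\coth(2j)p_\tau(j)$ is a positive mixture of centered Gaussian densities. Since $\coth(2j)|F|p_\tau$ is integrable, Fubini's theorem gives the first claim.

For the second, let $y(\tau)=\int_0^\infty Yp_\tau\,dj$. We have $2\partial_\tau p_\tau=\partial_j^2p_\tau$, so two integrations by parts give

$$
2y'(\tau)+\omega^2y(\tau)=\int_0^\infty(Y''+\omega^2Y)p_\tau\,dj+Y'(0)p_\tau(0)\ge0 .
$$

Hence $e^{\omega^2\tau/2}y(\tau)$ is non-decreasing. It tends to $0$ as $\tau\downarrow0$, so $y\ge0$. ∎

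*Proof of Theorem 3.* The case $t=0$ is trivial. Take first $\beta=1$ and $J\sim N(0,\tau)$, and fix $t,\xi>0$. Define

$$
Y_0(j)=\frac{\sin\omega j}{\omega},\qquad (SF)(j)=\int_0^jY_0(j-y)\coth(2y)F(y)\,dy .
$$

Consider the Banach space of continuous functions on $(0,\infty)$ with norm $\|F\|=\sup_j|F(j)|/(je^{Aj})$, where $A>\max(1,4t\xi)$. Since $|Y_0(j)|\le j$ and $y\coth2y\le y+\frac12$,

$$
|SF(j)|\le\|F\|\int_0^j(j-y)\big(y+\tfrac12\big)e^{Ay}\,dy\le\Big(\frac1{A^2}+\frac1{2A}\Big)\|F\|\,je^{Aj}.
$$

Therefore $2t\xi\|S\|<1$. Variation of constants in (10) gives $M_{\pm\xi}=mY_0\pm2t\xi\,SM_{\pm\xi}$. The quantities $m$, $\omega$ and $S$ are the same for both signs. Expanding in Neumann series and subtracting,

$$
M_\xi-M_{-\xi}=2m\sum_{k\text{ odd}}(2t\xi)^kS^kY_0 ,\tag{11}
$$

with convergence in norm.

The function $Y_0$ is Gauss-positive by part 2 of Proposition 9. For $F$ in our space, $Y=SF$ satisfies $Y(0)=Y'(0)=0$ and $Y''+\omega^2Y=\coth(2j)F$, with the required growth bounds. So the two parts of Proposition 9 together show that $S$ preserves Gauss-positivity. By (9) and (11),

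$$
\mathbb E\int_0^\infty\sin\big(tf(|J|,h)\big)\sin(\xi h)\,f_h(|J|,h)\,dh=\tfrac14\,\mathbb E\big[M_\xi(|J|)-M_{-\xi}(|J|)\big]\ge0.\tag{12}
$$

Now let $g(h)=\mathbb Ee^{itf(J,h)}=\mathbb E\cos\big(tf(|J|,h)\big)$. This is an even function, and $g(\infty)=e^{-\tau t^2/2}$. For $j,h\ge0$ we have $0\le j-f(j,h)\le e^{-2h}\sinh2j$, so $g-g(\infty)$ is integrable. Integration by parts and (12) give

$$
\int_0^\infty\big(g(h)-g(\infty)\big)\cos(\xi h)\,dh=-\frac1\xi\int_0^\infty g'(h)\sin(\xi h)\,dh\ge0 .
$$

A bounded, continuous, integrable function with non-negative Fourier transform is positive definite. Adding the constant $g(\infty)>0$ shows that $g$ is positive definite.

Rescaling $(J,h,t)$ to $(\beta J,\beta h,t/\beta)$ extends this to every finite $\beta$. Positive definiteness is preserved by mixtures and pointwise limits, and $\sigma=0$ gives $g\equiv1$. It therefore holds for all Gaussian mixtures and for $\beta=\infty$.

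In every case, $g$ is continuous and even, with $g(0)=1$. Bochner's theorem gives a unique $\nu_t$ satisfying (4) for finite $h$. Finally,

$$
\nu_t(\{0\})=\lim_{R\to\infty}\frac1R\int_0^Rg(h)\,dh=g(\infty),
$$

which is (4) for $h=\pm\infty$. ∎

### B. Estimates on the frequency kernel

For bounded measurable $F$ on $(0,\infty)$, let

$$
KF(t)=\int_{(0,\infty)}F\,d\nu_t,\qquad W(t)=\min(t^2,1).
$$

Below, $c$ and $C$ denote positive constants that do not depend on $t$.

**Proposition 10.** *Let $J$ be a Gaussian mixture.*

1. *If $\mathbb EJ^2<\infty$, then $K1\le CW$.*
2. *For each $\mu\ne\delta_0$, $K(1-|a_\mu|)\ge cW$.*
3. *There is $\varepsilon>0$ such that $K\mathbf 1_{[\varepsilon,\infty)}\ge cW$.*

*Proof.* Part 1 follows from $K1\le1$ and $K1(t)=1-\mathbb E\cos tJ$.

Fix $b_0>0$ and let $r=f(1,b_0)>0$. The law of $J$ dominates a positive multiple of Lebesgue measure on $[-1,1]$. For $|h|\ge b_0$, the map $j\mapsto f(j,h)$ is $1$-Lipschitz, and the image of $[-1,1]$ contains $[-r,r]$. So the law of $f(J,h)$ dominates the same multiple of Lebesgue measure on $[-r,r]$. Uniformly over $|h|\ge b_0$, this gives

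$$
\int(1-\cos\xi h)\,\nu_t(d\xi)=1-\mathbb E\cos\big(tf(J,h)\big)\ge c\int_{-r}^r(1-\cos tu)\,du\ge c'W(t).\tag{13}
$$

For $\xi>0$,

$$
1-|a_\mu(\xi)|\ge\int(1-|\cos\xi h|)\,\mu(dh)\ge\frac14\int(1-\cos2\xi h)\,\mu(dh),
$$

also when $\mu$ charges $\pm\infty$. Choose $b_0$ with $\mu(|h|\ge b_0)>0$ and apply (13) to obtain part 2.

For part 3, choose $R$ with $p=\mathbb P(0<\sigma\le R)>0$. Let $\tilde\nu_t$ be the kernel of $J$ conditioned on this event. By linearity and uniqueness in (4), $\nu_t\ge p\tilde\nu_t$. Applying (13) with $h=1$ and part 1 to $\tilde\nu_t$ gives

$$
cW(t)\le\int(1-\cos\xi)\,\tilde\nu_t(d\xi)\le\tfrac12\varepsilon^2CW(t)+2\tilde\nu_t([\varepsilon,\infty)).
$$

Now take $\varepsilon$ small. ∎

### C. Proof of Theorem 6

Let $\Gamma(y)=1-\mathbb E(1-y)^d$ for $y\in[0,1]$. This function is continuous, non-decreasing and concave, with $\Gamma(0)=0$. For measurable $F:(0,\infty)\to[0,1]$, put $\mathcal TF=\Gamma(KF)$. The branching property gives

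$$
\mathcal T^nF(t)=1-\mathbf E_t\prod_{|v|=n,\ \xi_v>0}\big(1-F(\xi_v)\big).
$$

Thus $\mathcal T^n1(t)=\mathbf P_t(Z_n>0)$ decreases to the survival probability $s(t)=1-\hat\mu_\infty(t)$, and $s=\Gamma(Ks)$.

Take $F=1-|a_\mu|$. The expectation in Theorem 6 equals $\mathcal T^n1(t)-\mathcal T^nF(t)$. It therefore suffices to prove

$$
\liminf_{n\to\infty}\mathcal T^nF\ge s.\tag{14}
$$

If $\mu_\infty=\delta_0$, then $s=0$ and there is nothing to prove. Otherwise $\lambda>1$ by Proposition 7. Hence $\mathbb P(d\ge2)>0$, and $\Gamma$ is strictly concave.

We first show that

$$
cW\le Ks\le CW.\tag{15}
$$

The lower bound is part 2 of Proposition 10, since $a_{\mu_\infty}\ge0$ by (7). For the upper bound, let $u=f(J,h)$ with $h\sim\mu_\infty$. Then $Ks(t)=1-\mathbb E\cos tu$ and $Ks\le1$. Moreover $\mathbb Eu^2\le\min(\mathbb EJ^2,\mathbb Eh^2)$. This is finite under either hypothesis of Theorem 1, by Proposition 7.

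Define the comparison index

$$
\kappa_n=\max\{\kappa\in[0,1]:\ K\mathcal T^nF\ge\kappa\,Ks\ \text{ on }(0,\infty)\}.
$$

By (15) and part 2 of Proposition 10, $\kappa_0>0$.

Let $\Delta_\kappa(y)=\Gamma(\kappa y)-\kappa\Gamma(y)$. By concavity, $\Delta_\kappa$ is non-negative and non-decreasing in $y$. By strict concavity, it is positive when $0<\kappa<1$ and $y>0$. Take $\varepsilon$ from Proposition 10 and set $y_0=\inf_{\xi\ge\varepsilon}Ks(\xi)$, which is positive by (15). Then

$$
\mathcal T^{n+1}F\ge\Gamma(\kappa_nKs)=\kappa_ns+\Delta_{\kappa_n}(Ks)\ge\kappa_ns+\Delta_{\kappa_n}(y_0)\,\mathbf 1_{[\varepsilon,\infty)}.\tag{16}
$$

Part 3 of Proposition 10 and (15) give $K\mathbf 1_{[\varepsilon,\infty)}\ge c_1Ks$ for some $c_1>0$. Applying $K$ to (16), we obtain

$$
\kappa_{n+1}\ge\min\{1,\ \kappa_n+c_1\Delta_{\kappa_n}(y_0)\}.
$$

So $\kappa_n$ increases to a positive limit. The limit cannot be less than $1$, since $\Delta_\kappa(y_0)$ is continuous and positive for $0<\kappa<1$. Hence $\kappa_n\to1$, and (16) proves (14). ∎

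### D. Proof of Theorem 2

Parts 1 and 2 of Proposition 10 give $\rho\in(0,1)$ such that $K|a_H|\le\rho\,K1$. This constant does not involve the tree.

Condition on the frequencies up to depth $k$. For $v\in L_{k+1}$, put

$$
q_v=\nu_{\xi_{v^-}}(\{0\}),\qquad r_v=K|a_H|(\xi_{v^-})\le\rho(1-q_v).
$$

The conditional expectation of $\mathbf 1\{Z_{k+1}>0\}\prod_{|v|=k+1}|a_H(\xi_v)|$ is

$$
\prod_v(q_v+r_v)-\prod_vq_v\le\rho\Big(1-\prod_vq_v\Big)\le\rho .
$$

The first inequality holds because every term in the expansion of the left side contains at least one factor $r_v$. By induction,

$$
\mathbf E_t\Big[\prod_{0<|v|\le k}|a_H(\xi_v)|\,;\ Z_k>0\Big]\le\rho^k.\tag{17}
$$

Define $\varphi_T(t)$ by (8) on the tree $T$, and compare it with the average of (5) over the fields, multiplied by $\varphi_H(t)$. The two integrands agree on $\{Z_n=0\}$. On the complement, each is bounded in absolute value by $\prod_{0<|v|<n}|a_H(\xi_v)|$. Hence (17) with $k=n-1$ gives

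$$
\big|\mathbb E\exp(it\,h_o^{n,b})-\varphi_T(t)\big|\le2\rho^{n-1}\qquad(t>0).
$$

Negative $t$ follow by conjugation. The laws of $h_o^{n,b}$ are tight, since $|h_o|\le|H_o|+\sum_{|v|=1}|J_v|$. So the limit is the characteristic function of a law $\mu_T$. ∎

## IV. Implications

Throughout this section, $\beta<\infty$.

### A. Infinite-volume states on a tree

Let $b^n$ be any sequence of deterministic boundary conditions. Let $G_n$ be the Gibbs measure (2), extended to $\{\pm1\}^T$ by setting the deeper spins to $+1$. Aizenman and Wehr [19] construct a *metastate* by taking a subsequential limit of the joint law of the disorder and $G_n$, and conditioning on the disorder. Here no subsequence is needed, and all such boundary conditions give the same result.

**Corollary 11.** *Under the hypotheses of Theorem 2, $\big((J_v),(H_v),G_n\big)$ converges in law. The limit does not depend on $(b^n)$.*

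*Proof.* Fix $k<n$. The marginal of $G_n$ on depths at most $k$ is the measure (2) of depth $k$, with boundary fields $(h_v)_{v\in L_k}$ given by (3). These fields are independent of each other, of the couplings up to depth $k$, and of the external fields at depths less than $k$. By Theorem 2, applied to the subtrees, each converges in law to a limit that does not depend on $(b^n)$. The marginal is a continuous function of these finitely many variables. Since $k$ is arbitrary, the claim follows. ∎

### B. The Edwards–Anderson order parameter

Let $q(\mu)=\int\tanh^2(\beta h)\,\mu(dh)$. Spontaneous spin glass order can be defined by freezing the boundary spins, or by applying a field and then sending it to zero. The duality shows that the two definitions agree.

**Corollary 12.** *Under the hypotheses of Theorem 1, let $\mu_*^\eta$ be the limit law for the field $\eta H$. Then $q(\mu_*^\eta)\ge q(\mu_\infty)$ for all $\eta$, and $\mu_*^\eta\to\mu_\infty$ as $\eta\to0$. Moreover,*

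$$
q(\mu_\infty)=\int_0^\infty s(t)\,\pi_\beta(t)\,dt,\qquad\pi_\beta(t)=\frac{t}{\beta^2\sinh(\pi t/(2\beta))}.
$$

*Proof.* By (7) and (8), $|\hat\mu_*^\eta(t)|\le\hat\mu_\infty(t)$. Dominated convergence in (8) gives $\hat\mu_*^\eta(t)\to\hat\mu_\infty(t)$. The statements about $q$ follow from $\operatorname{sech}^2(\beta h)=\int_0^\infty\cos(th)\,\pi_\beta(t)\,dt$. ∎

Since $\pi_\beta$ is a probability density, the zero-field order parameter is itself a survival probability: that of the frequency process started from a random frequency.

### C. The replica-symmetric variational bound

Let $d$ be Poisson with mean $\bar d>0$, and assume $\mathbb E|J|,\mathbb E|H|<\infty$. With $\theta_i=\theta(J_i)$ and $m_i=\tanh\beta h_i$, where $h_i\sim\mu$, define

$$
\mathcal P(\mu)=\frac{\bar d}2\,\mathbb E\log\cosh\beta J+\mathbb E\log\sum_{x=\pm1}e^{\beta Hx}\prod_{i\le d}(1+x\theta_im_i)-\frac{\bar d}2\,\mathbb E\log(1+\theta_1m_1m_2).
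$$

The infimum of $\mathcal P$ is the replica-symmetric upper bound on the pressure of the Viana–Bray model [20], [21]. Since $J$ is symmetric, both $\mathcal P(\mu)$ and $\mathcal Q\mu$ depend only on the law of $|h|$.

**Corollary 13.** *Let $J$ be a Gaussian mixture. A law $\mu$ on $[-\infty,\infty]$ minimizes $\mathcal P$ if and only if $|h|$ has the same distribution under $\mu$ as under $\mu_*$.*

*Proof.* For $|y|\le1$ we have $|\log(1+\theta(J)y)|\le2\beta|J|$. Thus $\mathcal P$ is continuous on the compact space of laws on $[-\infty,\infty]$, and it has a minimizer.

Let $q_k(\mu)=\int\tanh^{2k}(\beta h)\,\mu(dh)$. For independent $h\sim\mu$ and $h'\sim\mu'$, put

$$
B(\mu,\mu')=\mathbb E\log\big(1+\theta(J)\tanh\beta h\,\tanh\beta h'\big)=-\sum_{k\ge1}\frac{\mathbb E\,\theta(J)^{2k}}{2k}\,q_k(\mu)\,q_k(\mu'),
$$

and extend $B$ bilinearly. Adding one factor with field law $\mu'$ to the middle term of $\mathcal P(\mu)$ changes that term by $B(\mu',\mathcal Q\mu)$. Differentiating the Poisson intensity along $\mu_z=(1-z)\mu+z\mu'$ therefore gives

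$$
\frac{d}{dz}\mathcal P(\mu_z)=\bar d\,B(\mu'-\mu,\ \mathcal Q\mu_z-\mu_z).\tag{18}
$$

Let $\mu$ be a minimizer, and take $\mu'=\mathcal Q\mu$ and $z=0$. The derivative is negative unless $q_k(\mathcal Q\mu)=q_k(\mu)$ for all $k$. So $|h|$ has the same law under $\mu$ and $\mathcal Q\mu$. It follows that $\mathcal Q\mu$ is both a fixed point and a minimizer.

By Theorem 1, it remains only to exclude $\delta_0$ when the field is zero and $\lambda>1$. Take $\mu_z=(1-z)\delta_0+z\mu_*$. With $u=f(J,h)$, the logarithm in the definition of $B$ equals

$$
\log\cosh\beta(u+h')-\log\cosh\beta u-\log\cosh\beta h' .
$$

Also $\log\cosh\beta x=\beta^2\int_0^\infty(1-\cos tx)\,t^{-2}\pi_\beta(t)\,dt$. Since $u$ is symmetric, for $\mu'$ of finite variance we get

$$
B(\mu_*,\mu')=-\beta^2\int_0^\infty Ks(t)\,\big(1-a_{\mu'}(t)\big)\,t^{-2}\pi_\beta(t)\,dt .
$$

For $0<z<1$, strict concavity gives $1-a_{\mathcal Q\mu_z}=\Gamma(zKs)>zs=1-a_{\mu_z}$. As $B(\delta_0,\cdot)=0$, the derivative (18) is negative. Hence $\mathcal P(\mu_*)<\mathcal P(\delta_0)$. ∎

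## V. Further extensions

### A. The Lévy spin glass

Fix $\alpha\in(0,2)$. In the Lévy spin glass [22], the couplings at a vertex form a Poisson process $(J_i)$ with intensity $\Pi(dj)=\frac\alpha2|j|^{-1-\alpha}dj$. Let $\mathcal Q\mu$ be the law of $H+\sum_if(J_i,h_i)$, summed in decreasing order of $|J_i|$. The series converges almost surely, because the signs of its terms are independent and symmetric and $\sum_iJ_i^2<\infty$.

**Theorem 14.** *The conclusions of Theorem 1 hold for this operator, for all $\beta\in(0,\infty]$ and all laws of $H$, with $\lambda=\int\theta(j)^2\,\Pi(dj)$.*

*Proof.* By scaling, $\Pi=\int_0^\infty N(0,\sigma^2)\,c_\alpha\sigma^{-1-\alpha}d\sigma$ for some $c_\alpha>0$. Let $\nu_t$ be the corresponding mixture of the Gaussian kernels of Theorem 3, restricted to $(0,\infty)$. Its total mass is

$$
K1(t)=\int(1-\cos tj)\,\Pi(dj)=C_\alpha t^\alpha .
$$

The Poisson formula gives $\widehat{\mathcal Q\mu}(t)=\varphi_H(t)\exp\big(-K(1-a_\mu)(t)\big)$. Thus $\mathcal Q$ has tight range and is weakly continuous on laws on $\mathbb R$.

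Let a particle of frequency $t$ have children whose frequencies form a Poisson process of intensity $\nu_t$. Then (6) and (7) hold for this branching process. The proofs of Theorems 6 and 1 apply with

$$
\Gamma(y)=1-e^{-y}\quad(y\ge0),\qquad W(t)=\min(t^2,t^\alpha),
$$

once we check parts 2 and 3 of Proposition 10, the upper bound in (15), and the threshold.

*Kernel estimates.* Restrict the mixture to $\sigma\le1$. The resulting intensity has finite second moment and is dominated by $\Pi$, so its kernel has mass at most $CW(t)$. Its density is at least $c|j|^{-1-\alpha}$ on $[-1,1]$. For $|h|\ge b_0$ and $|j|\le1$, concavity gives $|f(j,h)|\ge r|j|$, where $r=f(1,b_0)$. The argument for (13) now yields the lower bound

$$
c\int_{-r}^r(1-\cos tu)\,|u|^{-1-\alpha}\,du\ge c'W(t).
$$

Parts 2 and 3 of Proposition 10 follow as before.

*Upper bound in (15).* Let $h\sim\mu_\infty$ and $V_L=\mathbb E\min(h^2,L)$. As in (19) below,

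$$
V_L\le\int\mathbb E\min(j^2,h^2,L)\,\Pi(dj)=C\,\mathbb E\big[\min(h^2,L)^{1-\alpha/2}\big]\le CV_L^{1-\alpha/2}.
$$

Hence $\mathbb Eh^2$ and $\int\mathbb Ef(j,h)^2\,\Pi(dj)$ are finite. So $Ks(t)\le Ct^2$, while $Ks(t)\le K1(t)=C_\alpha t^\alpha$.

*Threshold.* Use the proof in the Appendix, with expectation over $J$ replaced by integration against $\Pi$, and with $\mathbb Ed$ and $d_k$ replaced by $1$. The required inequality for $\Gamma$ is $\Gamma(y)\ge y-y^2$. The implication $V_n\to0\Rightarrow U_n\to0$ follows by dominated convergence, with dominating function $\min(j^2/\delta^2,1)$. ∎

### B. The hypothesis on the couplings

Take $J=\pm1$ with equal probabilities, $\beta=\infty$, $d=3$ and $H=0$. If $h$ is integer-valued and $p=\mathbb P(h=0)$, then $f(J,h)$ is symmetric on $\{-1,0,1\}$ with mass $p$ at zero. One step of the recursion replaces $p$ by

$$
p^3+\tfrac32\,p(1-p)^2 .
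$$

This map fixes $0$, $1/5$ and $1$, so $\mathcal Q$ has at least two non-trivial fixed points. Such lattice solutions are familiar in the physics literature.

Theorem 3 also fails for these couplings at every temperature, since (4) forces $\mathbb E\cos tJ\ge0$. A proof of uniqueness for $\pm1$ couplings at positive temperature would therefore need a different argument.

## Appendix: Proof of Proposition 7

**Finite variance.** Suppose $\mathbb Ed<\infty$. Let $h\sim\mu_\infty$, and write $h\overset{d}{=}\sum_{i\le d}u_i$ with $u_i=f(J_i,h_i)$. Given $d$ and the $|u_i|$, the signs of the non-zero $u_i$ are independent and uniform. By Jensen's inequality, $V_L=\mathbb E\min(h^2,L)$ satisfies

$$
V_L\le\mathbb E\min\Big(\sum_{i\le d}u_i^2,\,L\Big)\le\mathbb Ed\cdot\mathbb E\min(J^2,h^2,L)\le\mathbb Ed\,\big(R^2+\mathbb P(|J|>R)\,V_L\big).\tag{19}
$$

Choose $R$ with $\mathbb Ed\cdot\mathbb P(|J|>R)\le\frac12$ and let $L\to\infty$. This gives $\mathbb Eh^2<\infty$.

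**The case $\lambda\le1$.** Here $\mathbb Ed<\infty$, because $\mathbb E\,\theta(J)^2>0$. We have $|f(j,h)|\le|\theta(j)h|$, strictly when $0<|j|<|h|$. If $\mu_\infty\ne\delta_0$, the event $0<|J|<|h|$ has positive probability. Then

$$
0<\mathbb Eh^2=\mathbb Ed\cdot\mathbb Ef(J,h)^2<\lambda\,\mathbb Eh^2\le\mathbb Eh^2,
$$

a contradiction.

**The case $\lambda>1$.** Put $\chi(x)=1-e^{-x^2}$, $d_k=\mathbb E\min(d,k)$ and $\theta_r(j)=f(|j|,r)/r\le1$. As $r\downarrow0$, $\theta_r(j)$ increases to $|\theta(j)|$. We can therefore choose $k$, $r$ and then $\delta>0$ such that

$$
d_k\gamma>1,\qquad\text{where }\gamma=\chi(r/\delta)\,\mathbb E\,\theta_r(J)^2 .
$$

Let $h_n\sim\mathcal Q_0^n\delta_\infty$, and set $V_n=\mathbb E\chi(h_n/\delta)$ and $U_n=\mathbb E\chi\big(f(J,h_n)/\delta\big)$. Every $h_n$ is non-trivial, so $V_n>0$.

Concavity and monotonicity give $|f(j,h)|\ge\theta_r(j)\min(|h|,r)$. Also $\chi(ax)\ge a^2\chi(x)$ for $0\le a\le1$, and $\chi(\min(x,y))\ge\chi(x)\chi(y)$ for $x,y\ge0$. Together these imply

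$$
U_n\ge\gamma V_n.\tag{20}
$$

Let $N$ be the normal law with mean $0$ and variance $2/\delta^2$, so that $\chi(x/\delta)=\int(1-\cos tx)\,N(dt)$. The function

$$
\psi_n(t)=\mathbb E\big[1-\cos\big(tf(J,h_n)\big)\big]=K\mathcal T^n1(|t|)
$$

takes values in $[0,1]$ and has integral $U_n$ against $N$. It is at most $C(1+t^2)U_n$, because $1-\cos tx\le C(1+t^2)\chi(x/\delta)$. Since $\Gamma(y)\ge d_ky-k^2y^2$,

$$
V_{n+1}=\int\Gamma(\psi_n)\,dN\ge U_n\,(d_k-C'U_n).
$$

If $\mu_\infty=\delta_0$, then $V_n\to0$ and hence $U_n\to0$. Combining the last display with (20) gives $\liminf_n V_{n+1}/V_n\ge d_k\gamma>1$. This contradicts $V_n\to0$. ∎
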